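# A First-Order Phase Transition in a Quantum Coulomb System

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two species of quantum point particles in $\mathbb R^3$, with equal charges and different masses, in a uniform neutralizing background. The light particles are bosons, and the only interaction is the Coulomb potential. If the mass ratio is large enough, there is an interval of densities in which the thermodynamic free energy is not differentiable, at every sufficiently low temperature. At the transition, the concentration of light particles jumps from almost zero to almost one.

The proof is variational. It uses no symmetry between the phases, no cluster expansion and no knowledge of their microscopic structure.

## Introduction

The free energy of a large system of charged particles is proportional to its volume:
$$F(\Lambda,T,\mu)\sim f(T,\mu)\,|\Lambda|.$$
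This was proved by Lieb and Lebowitz [LL] for electrons and nuclei, by Lieb and Narnhofer [LN] for particles in a uniform background, and by Fefferman [F] for electrons in a crystal. Hainzl, Lewin and Solovej [HLS1, HLS2] derived the limit from a few general properties. The main ones are an electrostatic inequality of Graf and Schenker [GS] and the strong subadditivity of entropy [LR].

A principal reason for constructing $f$ is that it can be singular, whereas $F$ is analytic for $T>0$. The singularities are the phase transitions, and the existence theorems do not say whether there are any. To our knowledge, none has been established for a three-dimensional continuum system of point charges with only Coulomb forces.

The known results on Coulomb systems concern other settings. Reflection positivity gives order in the lattice Coulomb gas [FILS], the two-dimensional lattice gas has a Kosterlitz–Thouless transition [FS], and one-dimensional jellium is periodic at all temperatures [Ku].

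In the continuum, transitions are known for specially chosen interactions. Examples are the symmetric Widom–Rowlinson mixture [R], a quantum version of it [CaP], Kac potentials with a four-body repulsion [LMP] or a box structure [HJLP], saturated interactions [DR], and the radial pair potentials recently constructed in [O].

A Coulomb system leaves no freedom in the interaction, but one may still choose the masses. We take heavy particles and light bosons of the same charge in a uniform background, and we prove that
$$\mu\mapsto f(T,\mu)\quad\text{is not differentiable, for all }0\le T\le T_0.$$
Here $\mu$ is the chemical potential of the bosons. That zero-point motion should separate isotopes is an old prediction [PBJ].

The mechanism is simple. The heavy particles are almost classical, and at density $x$ they have the correlation energy $-c_*x^{4/3}$ per unit volume. The bosons, at density $1-x$, have almost none. This energy is concave in $x$, so mixing is unfavorable. Moreover the boson density cannot vary quickly, so an interface between the two phases is thick and expensive.

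Like the theory of Lebowitz and Penrose [LP], this argument only gives a singularity in a limit, here that of infinite mass ratio. At finite mass ratio it makes errors proportional to the volume, and these exceed the cost of any large interface. The usual remedy is the theory of Pirogov and Sinai [PS], which rests on convergent expansions for the two phases. No such expansions are known here. One phase is presumably a Wigner crystal and the other a charged superfluid.

Our proof has three parts.

1. We locate the large interfaces of the Gibbs state by measurements along a sparse grid of lines, and we remove them. This gains a free energy proportional to their area.
2. We cover space with pieces of one phase, taken from independent copies of the state. Strong subadditivity shows that nothing is lost in the bulk. The main estimate is that the pieces can be screened and glued, with their condensates joined coherently, at a cost much smaller than the gain.
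3. An induction on the mesh of the grid shows that large interfaces are rare, and that both phases have the equilibrium free energy.

Several ingredients have a history. The use of strong subadditivity to control irregular domains goes back to [RR] and is central in [HLS1]. The random covering is Matheron's dead leaves model. Screening through the electric field follows the strategy of [SS, AS] for classical gases. The projection from a random center is due to Hardt, Kinderlehrer and Lin [HKL], and the interface bound is of Modica–Mortola type [Mo].

The paper is organized as follows. Section 1 contains the main theorem and the three estimates on which it rests. Section 2 contains the proofs.

## 1. Main results

### 1.1. Definitions

Let $\Lambda=(0,L)^3$ and $D(\rho)=\frac12\iint\rho(x)\rho(y)|x-y|^{-1}dx\,dy$. The *heavy* particles are spinless fermions or bosons. The *light* particles are spinless bosons, and the word "boson" will always refer to them. On the tensor product of the two Fock spaces over $L^2(\Lambda)$, with Dirichlet boundary conditions, we consider
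$$H=-\eta\sum_{j\ \rm heavy}\Delta_j-K\sum_{j\ \rm light}\Delta_j+\sum_{i<j}\frac1{|x_i-x_j|}-\sum_j\int_\Lambda\frac{dy}{|x_j-y|}+D(1_\Lambda).$$
The Coulomb sums run over all particles. With $N_b$ the number of bosons and $S$ the von Neumann entropy, we set
$$\mathcal F(\Gamma)=\operatorname{tr}(H-\mu N_b)\Gamma-TS(\Gamma),\qquad F(\Lambda,T,\mu)=\min_\Gamma\mathcal F(\Gamma).$$
Thus $F=-T\log\operatorname{tr}e^{-(H-\mu N_b)/T}$ for $T>0$. One chemical potential suffices, because the background fixes the total density.

Consider a random configuration in a cube $C$, with a bounded number of points and constant intensity $\rho>0$. We define
$$-c_*:=\inf\frac{\mathbb E\sum_{i<j}|x_i-x_j|^{-1}-D(\rho1_C)}{\rho^{4/3}|C|},\tag{1}$$
where the infimum is over all $C$, all $\rho$ and all such configurations. A single uniformly distributed point shows that $c_*>0$, and the Lieb–Oxford inequality gives $c_*<\infty$. The number $-c_*$ is the energy of the classical uniform electron gas [LLS1].

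### 1.2. The phase transition

**Theorem 1 (First-order phase transition).** *For every $\alpha\in(0,1/2)$ there are $\eta_0,K_0>0$ and an open interval $I\subset(c_*-\alpha,c_*+\alpha)$ with the following property. For each $0<\eta\le\eta_0$ there is $T_0>0$ such that, for all $K\ge K_0$ and $0\le T\le T_0$, the limit*
$$f(T,\mu)=\lim_{L\to\infty}L^{-3}F(\Lambda,T,\mu)$$
*exists for $\mu\in I$, and there is $\mu_c\in I$ with*
$$-\partial_\mu^-f(T,\mu_c)\le\alpha,\qquad-\partial_\mu^+f(T,\mu_c)\ge1-\alpha.$$

The proof is given in Section 2.1.

**Remark 1.** The quantity $-\partial_\mu f$ is the boson density. The theorem therefore gives a miscibility gap containing $[\alpha,1-\alpha]$.

**Remark 2.** For masses $m_h,m_b$ and background density $\rho$, scaling gives $\eta=\rho^{1/3}/(2m_h)$ and $K=\rho^{1/3}/(2m_b)$ when $\hbar=e=1$. The theorem applies on an interval of densities as soon as $m_h/m_b>K_0/\eta_0$.

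**Remark 3.** The mass ratio we need is very large. We do not prove that either phase is crystalline or Bose condensed, and we do not treat matter without a background.

### 1.3. The local free energy

**Parameters.** We fix a small $\delta>0$ and set
$$M=\delta^{-4},\qquad\varepsilon=\delta^6,\qquad R=1/\varepsilon,\qquad\xi=\sqrt K,\qquad a=\lceil M\xi\rceil .$$
The length $\xi$ is the thickness of an interface. Note that
$$\varepsilon a^3\le2\delta^2\xi a^2.\tag{2}$$
An integer $\ell\ge R$ and a number $\kappa>0$, which depend only on $\delta$, are fixed in Section 2.3. The constants $c,C$ are universal, and $C_\delta$ depends only on $\delta$. The constants in $O(L^2)$ may depend on all parameters except $L$.

Throughout, $\delta$ is small enough, $\eta\le\eta_0(\delta)\le1$, $K\ge K_0(\delta)$, $T\le T_0(\delta,\eta)\le1$, $L$ is large, and
$$\mu\in I:=(c_*-C_1\varepsilon,\ c_*+C_1\varepsilon).$$
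The universal constant $C_1$ will be determined from the estimates at $\mu=c_*$.

*Unit cubes* and *blocks* are the cubes of the grids $\mathbb Z^3$ and $a\mathbb Z^3$. We write $|Q-Q'|$ for the sup-distance between the centers of two blocks, divided by $a$. The blocks *touch* if $|Q-Q'|\le1$. The cube $tQ$ is the concentric dilate of $Q$. We identify a set of blocks with its union.

**Energy.** Let $g(x)=R^{-3}g_1(x/R)$, where $g_1$ is a fixed smooth radial probability density supported in $B(0,1/2)$. By Newton's theorem,
$$v:=|x|^{-1}-g*g*|x|^{-1}$$
is nonnegative and supported in $B(0,R)$. Also $0\le\hat v\le4\pi/|k|^2$. Put $\bar v=\int v=cR^2$ and $v_0=D(g)\le C\varepsilon$.

For a configuration $X=(x_j)$, let $\rho=\sum_j\delta_{x_j}$ and $E=\nabla\Delta^{-1}g*(\rho-1_\Lambda)$. The part of the Coulomb energy with kernel $g*g*|x|^{-1}$ equals $2\pi\int|E|^2-v_0N$.

We denote by $N(U)$ and $N_b(U)$ the numbers of particles and of bosons in $U$. The forms $\sum_j\int1_U(x_j)|\nabla_j\Psi|^2$ for the two species are denoted by $\mathcal T_h(U)$ and $\mathcal T_b(U)$. The local energy is
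$$\begin{aligned}\mathcal E(U)={}&\eta\mathcal T_h(U)+K\mathcal T_b(U)+2\pi\int_U|E|^2+\frac12\sum_{x_i\in U}\sum_{j\ne i}v(x_i-x_j)\\&-(\bar v+v_0)N(U)-\mu N_b(U)+\Big(\frac{\bar v}2+c_*\Big)|U|.\end{aligned}$$
It is additive in $U$. When $U$ is a union of unit cubes $q$, errors will be controlled by
$$\mathcal K(U)=\eta\mathcal T_h(U)+K\mathcal T_b(U)+\int_U|E|^2+\kappa\sum_{q\subset U}N(q)^2+\varepsilon|U|.$$

All states below commute with the number of heavy particles, and $\langle\mathcal E\rangle$ and $\langle\mathcal K\rangle$ are finite. Let $S(U)$ be the entropy of the restriction of the state to $U$, and let
$$\Phi(U)=\langle\mathcal E(U)\rangle-TS(U),\qquad\widetilde F=F(\Lambda,T,\mu)+c_*|\Lambda|.$$
Let $\widetilde\Lambda$ be the union of the unit cubes within distance $2\ell$ of $\Lambda$. Since $v*1_\Lambda\le\bar v$, with equality away from the boundary,
$$\mathcal F(\Gamma)+c_*|\Lambda|\ge\Phi(\widetilde\Lambda)-O(L^2).\tag{3}$$

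**Entropy.** We use four standard facts. For localization in Fock space, see the appendix of [HLS2].

**(S1)** Entropy is concave. The entropies of localized states are subadditive and strongly subadditive [LR, HLS2].

**(S2)** If a random set of blocks $A\subset\Omega$ contains each block of $\Omega$ with the same probability $q$, then $\mathbb E\,S(A)\ge qS(\Omega)$. Hence $\mathbb E\,\Phi(A)\le q\Phi(\Omega)$.

This is Shearer's inequality. To prove it, order the blocks and write $S(A)$ as a sum of conditional entropies. By strong subadditivity, each term decreases if we condition on all earlier blocks of $\Omega$. Then take the expectation.

**(S3)** If one part of a bipartite system is measured, conditioning on the outcome lowers the entropy of the other part, on average, by at most the entropy of the measured part. This is Holevo's bound [H].

**(S4)** If $U$ is a union of unit cubes, then $S(U)\le\langle\mathcal T_h(U)+\mathcal T_b(U)+N(U)\rangle+C|U|$. This is the Gibbs principle for free particles with Neumann conditions on each cube.

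**The three estimates.** Let $C_x=x+[-\ell/2,\ell/2)^3$, and put
$$n_b(x)=\ell^{-3}N_b(C_x),\qquad W(t)=\min(t,|1-t|).$$

**Proposition 1 (Local lower bound).** *For every state and every finite union $U$ of unit cubes, with boundary area $|\partial U|$,*
$$\langle\mathcal E(U)\rangle\ge\Phi(U)\ge c\Big\langle\mathcal K(U)+\int_{C_x\subset U}W(n_b(x))\,dx\Big\rangle-C\varepsilon|U|-C_\delta|\partial U|.$$

We call $+$ the phase rich in bosons and $-$ the other one. The distance of a block $Q$ to these phases is measured by
$$m_Q^+=a^{-3}\int_{\frac32Q}(1-n_b)_+,\qquad m_Q^-=a^{-3}\sum_{j\ \rm light}\big(1-\operatorname{dist}(x_j,\tfrac32Q)\big)_+^2 .$$

**Proposition 2 (Cost of an interface).** *If a state is supported in $\{m_Q^+\ge\delta,\ m_Q^-\ge\delta\}$, then*
$$\Big\langle K\mathcal T_b(3Q)+\int_{C_x\subset3Q}W(n_b(x))\,dx\Big\rangle\ge c\,\delta^{2/3}\xi a^2.$$

For a union of blocks $P$, let $\partial_2P$ be the set of blocks of $P$ within distance $2$ of a block outside $P$.

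**Proposition 3 (Gluing).** *Let $\Gamma_1,\Gamma_2,\dots$ be finitely many states on cubes $\Lambda_1,\Lambda_2,\dots$, each with its own background. Let $P_i\subset\Lambda_i\cap\Lambda$ be disjoint unions of blocks. Then, for either sign $\sigma$,*
$$\widetilde F\le\sum_i\Big[\Phi_i(P_i)+C\xi a^2\sum_{Q\in\partial_2P_i}\big(\delta+\min\{1,\langle m_Q^\sigma\rangle_i\}\big)\Big]+C\varepsilon\Big|\Lambda\setminus\bigcup_iP_i\Big|+O(L^2).$$
*The last term does not depend on the states or on their number. When there are no pieces, the bound comes from a trial state whose boson density is $0$ if $\sigma=-$, and at least $1-3\varepsilon$ if $\sigma=+$.*

The point is that the cost $\delta\xi a^2$ of gluing is much smaller than the cost $\delta^{2/3}\xi a^2$ of an interface. Proposition 3 is proved in Section 2.2, and Propositions 1 and 2 in Sections 2.3 and 2.4.

## 2. Proofs

A *position measurement* is given by real Lipschitz functions $M_t(X)$, symmetric in each species, with $\sum_tM_t^2=1$. The sum may be an integral. After the outcome $t$, the state is $M_t\Gamma M_t$, normalized.

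On average, such a measurement does not change the law of $X$. By the IMS formula, it raises the kinetic energy in any set $U$ by a nonnegative amount, which is at most
$$K\Big\langle\sum_{x_j\in U}\sum_t|\nabla_jM_t|^2\Big\rangle.\tag{4}$$
A sequence of position measurements, even if chosen adaptively, is described by an ordinary joint law of $X$ and the outcomes.

### 2.1. Proof of Theorem 1: coexistence of two phases

Let $\Lambda'$ be the cube formed by the $n^3$ blocks at distance at least $2a$ from the complement of $\Lambda$.

**Step 1.** *Existence of the limit and choice of $\mu$.* By (3) and Propositions 1 and 3, we have $|\widetilde F|\le C\varepsilon L^3$. By (3), (S1) and Proposition 1 on $\widetilde\Lambda\setminus\Lambda'$, a minimizer satisfies $\Phi(\Lambda')\le\widetilde F+O(L^2)$. Tile a much larger cube, of side $L'$, with translates of $\Lambda'$, and apply Proposition 3 to translates of this minimizer. We get
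$$\limsup_{L'\to\infty}\frac{\widetilde F(L')}{L'^3}\le\frac{\widetilde F(L)+O(L^2)}{(na)^3}.$$
Hence $f$ exists on $I$. By concavity, the convergence is locally uniform.

At $\mu=c_*$ there is a universal $C_0$ such that every state has $\mathcal F+c_*|\Lambda|\ge-C_0\varepsilon L^3$, while the two trial states of Proposition 3 have $\mathcal F+c_*|\Lambda|\le C_0\varepsilon L^3$. Comparison with these states shows that a minimizer has boson density at most $1/4$ at $\mu=c_*-8C_0\varepsilon$, and at least $3/4-3\varepsilon$ at $\mu=c_*+8C_0\varepsilon$.

We take $C_1=9C_0$. There are then $\mu_L$, with $|\mu_L-c_*|\le8C_0\varepsilon$, and a minimizer $\Gamma$ at $\mu_L$ such that
$$\langle N_b\rangle=L^3/2.\tag{5}$$
At $T=0$ this may be a mixture of ground states. We work with $\Gamma$ and $\mu=\mu_L$ unless stated otherwise. Proposition 1 gives
$$\Big\langle\int_{C_x\subset\widetilde\Lambda}W(n_b)\Big\rangle\le C\varepsilon L^3.\tag{6}$$

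**Step 2.** *Detection of interfaces.* Let $\vartheta$ be Lipschitz with values in $[0,\pi/2]$, equal to $0$ on $[0,\delta]$ and to $\pi/2$ on $[2\delta,\infty)$. If $Q$ and $Q'$ touch or coincide, then $\frac32Q\cap\frac32Q'$ contains a cube of side $a/2$. Hence $m_Q^++m_{Q'}^-\ge1/9$. The functions
$$M_\pm=\cos\vartheta(m_Q^\pm),\qquad M_0=\sin\vartheta(m_Q^+)\sin\vartheta(m_Q^-)$$
therefore define a position measurement, with outcome $t_Q\in\{+,-,0\}$. If $t_Q=\pm$, then $m_Q^\pm\le2\delta$. If $t_Q=0$, then both $m_Q^\pm\ge\delta$. Touching blocks never have opposite signs.

We have $|\nabla m_Q^-|^2\le4a^{-3}m_Q^-$, and also $\sum_j|\nabla_jm_Q^+|\le C$. To see the latter, let $x$ run over a segment of length $\ell$ parallel to an axis. Particles which enter $C_x$ stay there until the end of the segment. So $N_b(C_x)$ has at most $\ell^3$ upward jumps starting below $\ell^3$, and the same holds in the reverse direction. The variation of $(1-n_b)_+$ on the segment is thus at most $2$, which gives the bound.

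By (4), one test costs at most $C_\delta K$ in energy. It costs at most $\log3$ in entropy, because $\Gamma\mapsto\sum_tM_t\Gamma M_t$ is doubly stochastic and there are three outcomes.

Fix $k\ge0$ and index the blocks by $\mathbb Z^3$. Choose $z$ uniformly in $(\mathbb Z/2^k\mathbb Z)^3$. The *frame* consists of the blocks having at least two coordinates congruent to those of $z$. We test the blocks of the frame in $\Lambda'$ and the outermost blocks of $\Lambda'$. Whenever we find a zero, we test all untested blocks of $\Lambda'$ within distance $3$ of it, and we continue until this stops.

Let $\omega$ be the record of this procedure, $\mathcal O$ the set of tested blocks, and $B$ the set of zeros found. The set $\mathcal O$ is connected. Put $\beta_k=n^{-3}\mathbb E\#B$. By (3), the conditional states satisfy
$$\mathbb E\,\Phi_\omega(\widetilde\Lambda)\le\widetilde F+C_\delta K(4^{-k}+\beta_k)n^3+O(L^2).\tag{7}$$

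As far as probabilities are concerned, we may suppose that all the $t_Q$ are drawn in advance, independently given $X$, and that the procedure reads some of them. For $k=0$ it reads all of them. Propositions 1 and 2, with (2) and (7), then give
$$\beta_k\le\beta_0\le C\delta^{4/3}\le\delta.\tag{8}$$

**Step 3.** *Labels.* Let $s_Q=t_Q$ if $t_Q\ne0$, and $s_Q=+$ otherwise. Join touching blocks of $\Lambda'$ by an edge. The cycles of this graph are generated by its triangles, a fact we use as in [T].

Let $\mathfrak c$ be a connected component of $\{t_Q=0\}$. Give an edge $QQ'$ the sign $s_Qs_{Q'}$ if it has an endpoint in $\mathfrak c$, and the sign $+$ otherwise. In a triangle with a vertex in $\mathfrak c$, all three edges carry the sign $s_Qs_{Q'}$. So the product around every triangle is $+$, and the edge signs can be written $\sigma^{\mathfrak c}_Q\sigma^{\mathfrak c}_{Q'}$.

If $\mathfrak c$ avoids the outermost blocks, we normalize $\sigma^{\mathfrak c}$ to be $+$ on them, and we put $V_{\mathfrak c}=\{\sigma^{\mathfrak c}=-\}$. At most $26\,\#\mathfrak c$ edges leave $V_{\mathfrak c}$. Define the labels
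$$\sigma_Q=s_Q\prod_{\mathfrak c\not\subset B}\sigma_Q^{\mathfrak c}.$$
A component not contained in $B$ avoids $\mathcal O$. Hence $\sigma_Q=s_Q$ on $\mathcal O$. Also $\sigma_Q$ is constant on each component of $\Lambda'\setminus B$, and each of these meets $\mathcal O$. The labels are therefore determined by $\omega$. We claim that
$$n^{-3}\,\mathbb E\#\{Q:\sigma_Q\ne s_Q\}\le C\sum_{j<k}2^j\beta_j.\tag{9}$$

Fix all the $t_Q$ and a component with $V_{\mathfrak c}\ne\emptyset$. Let $\pi_j$ be the probability that the frame of mesh $2^j$ misses $V_{\mathfrak c}$. A frame which meets $V_{\mathfrak c}$ also meets $\mathfrak c$. For each $Q$, the set $Q+\{0,\dots,2^j-1\}^3$ contains a uniformly distributed vertex of the frame. Summing over $Q\in V_{\mathfrak c}$ gives
$$\pi_j\,\#V_{\mathfrak c}\le\max_{|y|_\infty<2^j}\#\big(V_{\mathfrak c}\setminus(V_{\mathfrak c}-y)\big)\le C2^j\#\mathfrak c.$$
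We have $\pi_0=0$. For $k\ge1$, let $j<k$ be the largest index with $\pi_j\le1/2$. Then $\pi_k\le2\pi_{j+1}$, so
$$\pi_k\#V_{\mathfrak c}\le C2^j(1-\pi_j)\#\mathfrak c.$$
Now sum over $\mathfrak c$ and take the expectation. Since $\mathbb E\sum_{\mathfrak c}(1-\pi_j)\#\mathfrak c\le\beta_jn^3$ for each $j$, this proves (9).

**Step 4.** *The induction hypothesis.* We prove by induction that
$$\beta_k\le\delta4^{-k}+O(1/n).\tag{10}$$
Assume this for all $j<k$. Let $\Omega^\pm$ be the set of blocks with label $\pm$ that do not touch $B$, and put $p_\pm=n^{-3}\mathbb E\#\Omega^\pm$. We always have $m_Q^\pm\le8+a^{-3}\int_{2Q}W(n_b)$. Hence (6), (8) and (9) give
$$\mathbb E\sum_{Q\in\Omega^\sigma}m_Q^\sigma\le C\delta n^3.\tag{11}$$
Moreover $N_b(Q)\le a^3m_Q^-$ and
$$|N_b(Q)-a^3|\le a^3m_Q^++\int_{2Q}W(n_b)+C\ell a^2.$$
It follows that
$$\mathbb E\,N_b(\Omega^-)\le C\delta L^3,\qquad|\mathbb E\,N_b(\Omega^+)-p_+L^3|\le C\delta L^3.\tag{12}$$
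By (6) and (8), the rest of $\Lambda$ has mean volume and mean boson number at most $C\delta L^3$. With (5), we conclude that $p_\pm\ge1/4$.

The set $\widetilde\Lambda\setminus(\Omega^+\cup\Omega^-)$ contains $3Q$ for all $Q\in B$. We apply Propositions 1 and 2 to it, and use (S1), (2) and (7):
$$\mathbb E\big[\Phi_\omega(\Omega^+)+\Phi_\omega(\Omega^-)\big]+c\delta^{2/3}\xi a^2\beta_kn^3\le\widetilde F+C_\delta K4^{-k}n^3+O(L^2).\tag{13}$$

**Step 5.** *Covering the box with one phase.* Fix $\sigma$ and write $p=p_\sigma$. Take independent records $\omega_i$, and independent translations $y_i$ uniform in $a\{1-n,\dots,n-1\}^3$. Put
$$A_i=\Lambda'\setminus\bigcup_{j<i}\big(\Omega^\sigma(\omega_j)+y_j\big),\qquad P_i=A_i\cap\big(\Omega^\sigma(\omega_i)+y_i\big).$$
We apply Proposition 3 to the first $i_0$ translated conditional states, take the expectation, and let $i_0\to\infty$.

Let $q=n^3/(2n-1)^3\ge1/8$. One copy covers a given block of $\Lambda'$ with probability $qp$. The mean uncovered volume of $\Lambda'$ therefore tends to zero. For each block $Q\subset\Lambda'$, the event $Q+y_i\subset A_i$ is independent of $\omega_i$ and has probability $q(1-qp)^{i-1}$. These probabilities add up to $1/p$. By (S2), the bulk terms contribute at most $p^{-1}\mathbb E\,\Phi_\omega(\Omega^\sigma)$.

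A block $Q+y_i$ can belong to $\partial_2P_i$ for three reasons.

- $Q$ or $Q+y_i$ is within distance $2$ of the complement of $\Lambda'$. This contributes $O(L^2)$.
- $Q$ is within distance $3$ of $B(\omega_i)$. Then $Q$ was tested and $m_Q^\sigma\le2\delta$. This contributes at most $C\delta\xi a^2\beta_kn^3$.
- A block within distance $2$ of $Q+y_i$ was covered by an earlier copy.

For the third case, take two blocks of $\Lambda'$ within distance $2$. One copy covers the second but not the first with probability at most $C\beta_k+O(1/n)$. The probability that the first lies in $A_i$ and the second does not is thus at most
$$(i-1)(1-qp)^{i-2}\big(C\beta_k+O(1/n)\big).$$
This event is independent of $\omega_i$ and $y_i$. Summing over $i$ and using (11), we see that the third case contributes at most $C\delta\xi a^2\beta_kn^3+O(L^2)$.

Proposition 3 holds at any $\mu'\in I$. We have therefore shown that
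$$p_\sigma\widetilde F(\mu')\le\mathbb E\,\Phi_\omega(\Omega^\sigma)-(\mu'-\mu_L)\,\mathbb E\,N_b(\Omega^\sigma)+C\delta\xi a^2\beta_kn^3+O(L^2).\tag{14}$$

**Step 6.** *Conclusion.* Add (14) for the two signs at $\mu'=\mu_L$, and use (13). Since
$$(1-p_+-p_-)\widetilde F\le C\beta_k\varepsilon a^3n^3,$$
we obtain from (2) that
$$(c\delta^{2/3}-C\delta)\,\xi a^2\beta_k\le C_\delta K4^{-k}+O(1/n).$$
As $K/(\xi a^2)\to0$ when $K\to\infty$, this proves (10), with $K_0$ independent of $k$.

Now use (14) at $\mu'$ for the sign $\sigma$, and at $\mu_L$ for the other sign. With (13) and (10),
$$p_\sigma\widetilde F(\mu')+p_{-\sigma}\widetilde F(\mu_L)\le\widetilde F(\mu_L)-(\mu'-\mu_L)\,\mathbb E\,N_b(\Omega^\sigma)+C4^{-k}L^3+O(L^2).$$
We let $L\to\infty$ along a subsequence with $\mu_L\to\mu_c\in I$, and then $k\to\infty$, extracting further subsequences. Then $p_++p_-\to1$, and
$$f(T,\mu')\le f(T,\mu_c)-(\mu'-\mu_c)\rho_\sigma\qquad\text{for all }\mu'\in I,$$
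where $\rho_\sigma=\lim\mathbb E\,N_b(\Omega^\sigma)/(p_\sigma L^3)$. By (12), $\rho_-\le C\delta$ and $\rho_+\ge1-C\delta$. Choosing $\delta$ small in terms of $\alpha$ proves Theorem 1. ∎

### 2.2. Proof of Proposition 3: gluing

We keep each $\Gamma_i$ deep inside $P_i$. The rest of $\Lambda$ is filled with a coherent state of bosons and with new heavy particles. The latter are provided by the following lemma, which is proved at the end of this section.

**Lemma 4.** *The cube $\Lambda$ can be divided into equal cubes, called tiles, of side at most $C_\delta$, with the following property. Let $\mathcal V$ be a union of tiles, and let $p:\mathcal V\to[0,1+\varepsilon]$ have oscillation at most $1/C_\delta$ on each tile. There is a random family of normalized orbitals, with disjoint supports in $\mathcal V$, such that:*

- *the mean density is bounded by $C_\delta$ and equals $p+\operatorname{div}E_1$, where $|E_1|\le\varepsilon1_{\mathcal V}$;*
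- *heavy particles in these orbitals have mean kinetic plus interaction energy at most*
$$D(p+\operatorname{div}E_1)+\int_{\mathcal V}(C\varepsilon-c_*p^2).$$

We work with the product of the states $\Gamma_i$ and put $P=\bigcup_iP_i$, $\partial_2P=\bigcup_i\partial_2P_i$. At a point of $P_i$, the quantities $\rho,E,\mathcal E,\mathcal K$ and the boson annihilation field $\psi$ refer to the $i$-th factor. Particles of this factor outside $P_i$ never count in the kinetic energy or the entropy.

We use three more lengths. The integer $d=d(\delta)$ is fixed in Step 3, and $r=\xi^{1/2}$. Each block is divided into equal cubic *cells* $Y$ of side $\lambda\in[\xi^{9/10},2\xi^{9/10}]$.

**Step 1.** *Preliminaries.* Let $\mathcal A(X)=h_0+\sum_jh(x_j)$, with $h$ Lipschitz. Fix a smooth even real function $\phi$, supported in $[-1,1]$, with $\int\phi^2=1$. To *measure $\mathcal A$ with precision $\nu$* means to use
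$$M_y=\nu^{-1/2}\phi\big((y-\mathcal A)/\nu\big),\qquad y\in\mathbb R.$$
Given $X$, the error $y-\mathcal A$ has mean zero and is at most $\nu$ in absolute value. On average,
$$\langle\mathcal E(P)\rangle\text{ rises by at most }\frac{CK}{\nu^2}\Big\langle\sum_{x_j\in P}|\nabla h(x_j)|^2\Big\rangle,\qquad S(P)\text{ falls by at most }C+\frac{\langle\mathcal A^2\rangle}{\nu^2}.\tag{15}$$

The first bound is (4). For the second, realize the measurement by translating an auxiliary pointer in the state $\phi$ by $\mathcal A/\nu$. If the pointer is ignored, the system undergoes a mixture of the unitaries $e^{it\mathcal A}$. These factorize between $P$ and its complement, so $S(P)$ does not fall. By (S3), reading the pointer costs at most its entropy, which is at most $C+\langle x^2-\partial_x^2\rangle$.

Next we describe a cut. Given a union of blocks $P'$, let $\zeta(x)$ be the sup-distance from $x$ to the complement of $P'$. For an integer $\tau\in[a/2,3a/4]$, put
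$$G=\{\zeta>\tau\},\qquad\mathcal L=\{\tau<\zeta<\tau+d\},\qquad\mathcal L_t=\{|\zeta-\tau|<\lceil t\rceil\},\qquad\mathcal L^+=\mathcal L_{C_\delta}.$$
In a cube of side $a$, the set $\mathcal L_t$ is contained in boundedly many slabs of thickness $2\lceil t\rceil$ parallel to the faces. The same holds for $\mathcal L$, with thickness $d$.

Let $\chi=\sin(\pi(\zeta-\tau)/2d)$ on $\mathcal L$, $\chi=1$ on $G\setminus\mathcal L$, and $\chi=0$ elsewhere. Put $\theta=\chi^2$ and $\tilde\chi=\sqrt{1-\theta}$. Then
$$g*(\theta(\rho-1))=\operatorname{div}(\theta E)+s,\qquad s:=-E\cdot\nabla\theta+g*(\theta(\rho-1))-\theta\,g*(\rho-1).\tag{16}$$
The function $s$ is supported in $\mathcal L^+$. It is the charge that must be screened. For a cell $Y\subset Q$, the integral $s_Y=\int_Ys$ has the form of $\mathcal A$. Since $|\nabla_jE(x)|\le C_\delta(1+|x-x_j|)^{-3}$, the Cauchy–Schwarz inequality gives
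$$s_Y^2\le C_\delta\lambda^2\,\mathcal K(3Q\cap\mathcal L^+),\qquad|\nabla_js_Y|^2\le C_\delta\lambda^2\int_{Y\cap\mathcal L^+}\frac{dx}{(1+|x-x_j|)^6}.\tag{17}$$
For $Q\subset P'$, the function $s_Y$ depends on $P'$ only through the $26$ neighbors of $Q$.

We shall also use the trace inequality
$$\int_\Sigma|h-\bar h|^2\le Ct\,t'\int_{C}|\nabla h|^2.\tag{18}$$
Here $C$ is a cube of side $t$, $\Sigma\subset C$ is a slab of thickness $t'$ parallel to a face, and $\bar h$ is the average of $h$ against a probability density on $C$ of size $O(t^{-3})$. It holds for functions with values in a Hilbert space.

**Step 2.** *Construction of a collar.* In each $P_i$ we first *remove* the blocks that touch its complement. As long as some remaining block $Q$ touches a removed one and has not been examined, we examine it as follows.

(a) We measure all the $s_Y$, $Y\subset Q$, with precision $\xi^{5/2}$. This is done for every $\tau$ and for every choice of the neighbors of $Q$ that belong to $P'$. We also measure $\sum_j(1-\operatorname{dist}(x_j,Q))_+$ with precision $\xi^{31/10}$. If some outcome exceeds twice its precision in absolute value, $Q$ is *rejected* and removed.

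(b) With probability $1-\delta$ we do nothing more. Otherwise we remove all blocks of $P_i$ within a random distance of $Q$. The probability of removing up to distance at least $j\ge0$ is $\delta(1+j)^{-6}$. This choice is independent of everything before it.

At the end, let $\mathcal R$ be the removed set and $P'=P\setminus\mathcal R$. The *collar* $\mathcal C$ consists of the blocks of $P'$ that touch $\mathcal R$. They were all examined and not rejected. Hence, on the support of the conditional state,
$$|s_Y|\le3\xi^{5/2},\qquad N(Q)\le3\xi^{31/10}\qquad(Y\subset Q\in\mathcal C).\tag{19}$$
Put
$$\Xi=\mathcal R\cup\mathcal C,\qquad\mathcal X=\mathbb E\langle\mathcal K(\Xi)\rangle.$$
We call a term *negligible* if its expectation is $o(1)\mathcal X$ as $K\to\infty$ at fixed $\delta$, uniformly in everything else. For example, $o(a^3)\#\Xi$ is negligible.

If $Q$ is rejected, then $3Q\subset\Xi$. By (17), or by Cauchy–Schwarz for the particle number, the part of $\mathcal K(3Q)$ which is a function of $X$ is then at least $\xi^{16/5}/C_\delta$. So the volume of the rejected blocks is negligible.

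One use of (b) removes at most $C\delta$ blocks on average. An examined block lies in $\partial_2P$, or touches a block removed by (a) or (b). For small $\delta$ it follows that
$$a^3\,\mathbb E\#(\Xi\setminus\partial_2P)\le C\delta a^3\,\#\partial_2P+o(1)\mathcal X.\tag{20}$$

Fix $Q'\subset P_i$ and condition on $X$. While $Q'$ is present, examining $Q$ removes it with probability at least $\delta(1+|Q-Q'|)^{-6}$. Also $\sum_Q(1+|Q-Q'|)^{-6}\le C$. Treating separately the examinations before and after the removal of $Q'$, we get
$$\mathbb E\Big[\sum_{Q\subset P_i\ \rm examined}(1+|Q-Q'|)^{-6}\,\Big|\,X\Big]\le(\delta^{-1}+C)\,\mathbb P(Q'\in\mathcal R\mid X).\tag{21}$$
By (15), (17) and (21), the total kinetic cost of (a) is at most
$$C_\delta Ka\lambda^2\xi^{-5}\,\mathbb E\,N(\mathcal R)\le C_\delta\xi^{-1/5}\mathcal X.$$
The entropy cost is also negligible. Indeed, there are $O(\xi^{13/10})$ measurements per block. We have $\mathcal A^2/\nu^2\le9$ unless the block is rejected, and in that case the sum of these ratios is $o(1)\mathcal K(3Q)$.

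Finally, (b) removes an examined block $Q$ with probability $\delta$, independently of the current value of $\langle\mathcal K(Q)\rangle$. Later measurements can only raise this value on average, and their total effect is negligible. Therefore
$$\mathcal X\le3\delta^{-1}\,\mathbb E\langle\mathcal K(\mathcal R)\rangle.\tag{22}$$
Thus the energy that we throw away controls the energy in the collar.

**Step 3.** *The cut.* Choose $\tau$ uniformly and independently. For the cells that meet $\mathcal L^+$, measure $s_Y$ with precision $\lambda^2$, and call $y_Y$ the outcome. By (15), (17) and (21), the entropy cost is negligible. The kinetic cost, averaged over $\tau$, is at most $C_\delta K\lambda^{-2}a^{-1}\mathcal X$. After this measurement we thus have
$$\mathbb E\langle\mathcal K(\mathcal L_t)\rangle\le\big(Ct/a+C_\delta\xi^{-4/5}\big)\mathcal X,\qquad1\le t\le a/5.\tag{23}$$
In particular, $\mathcal K(\mathcal L_{C\lambda})$ is negligible.

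Let $\Psi$ be a purification of the conditional state. Squared norms and scalar products below include the expectation over all previous choices and outcomes.

Apply the second quantization of the isometry $h\mapsto\chi h\oplus\tilde\chi h$. This splits the particles into *kept* and *discarded* ones. Given $X$, each particle is kept independently with probability $\theta(x_j)$. We denote the two boson fields by $\psi_1,\psi_2$, and the density of all kept particles by $\rho_1$.

Take a grid of cubes $Z$ of side $r$, with a uniformly random offset, and let $\psi_Z=r^{-3}\int_Z\psi$. For each $Z\subset\{a/4<\zeta<\tau\}$, the constant boson mode of $Z$ is discarded. We measure this mode with the coherent-state resolution of the identity, obtaining a value $z_Z\in\mathbb C$ for $\psi_Z$.

Let $\mathcal U$ be the splitting, followed by the corresponding isometries into $L^2(\mathbb C)$. Then $\psi_1\mathcal U=\chi\,\mathcal U\psi$, and the commutation relations give
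$$\|(z_Z\mathcal U-\mathcal U\psi_Z)\Psi\|^2\le r^{-3}.\tag{24}$$
If the mode contains $k$ particles, $r^3|z_Z|^2$ has the Gamma law with mean and variance $k+1$. Moreover $0\le N_b(Z)-k\le r^2\mathcal T_b(Z)$, by the Neumann gap.

To each $Z$, assign a nearest measured cube $Z'$. Let $(h_Z)$ be a partition of unity subordinate to the cubes $3Z$, with $|\nabla h_Z|\le C/r$. On $\{a/3<\zeta<\tau+d\}$ define
$$w=\sum_Zh_Z\,\frac{z_{Z'}}{\max(1,|z_{Z'}|)}.$$
In this sum $Z'$ is within $Cr$ of $Z$. We have $|w|\le1$ and $|\nabla w|\le C/r$. We need three further estimates.

First, Poincaré's inequality and (24) give, on the domain of $w$,
$$K\,\mathbb E\int_{\mathcal L_t}|\nabla w|^2\le C\,\mathbb E\langle\mathcal K(\mathcal L_{t+Cr})\rangle+CKr^{-5}\,\mathbb E|\mathcal C|.\tag{25}$$
The last term is negligible.

Second, let $\Delta(x)=\mathcal U\psi(x)\Psi-w(x)\mathcal U\Psi$. We claim that $d$ can be chosen so that
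$$Kd^{-2}\int_{\mathcal L}\|\Delta(x)\|^2dx\le(\delta^2+o(1))\mathcal X.\tag{26}$$
There are three contributions. By (18), the differences $\psi(x)-\psi_{Z'}$ give at most $C(r/d)\,\mathbb E\langle\mathcal K(\mathcal L_{Cr})\rangle$. By (23), this is at most $(C/d+o(1))\mathcal X$. The error (24) gives at most $CKr^{-3}a^2\,\mathbb E\#\mathcal C$, which is negligible.

The third contribution comes from $(|z_Z|-1)_+^2$. By the Gamma law, its mean is at most $C\langle(r^{-3}N(Z)-1)_+^2\rangle+Cr^{-3}$. Let $\Sigma_Z=\{0<\operatorname{dist}(x,Z)<R+1\}$. Testing $\operatorname{div}E=g*\rho-1$ against a cutoff equal to $1$ within distance $R$ of $Z$, we find
$$N(Z)-r^3\le\int_{\Sigma_Z}(1+|E|).$$
We apply Cauchy–Schwarz, and average over the offset and over $\tau$. The result is
$$\frac{Kr^2}d\,\mathbb E\sum_{Z\subset\mathcal L_{Cr}}(r^{-3}N(Z)-1)_+^2\le\frac{C_\delta K}{d\,a\,r^2}\mathcal X\le\frac{C_\delta}d\mathcal X.$$
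This constant $C_\delta$ does not depend on $d$. Taking $d$ large proves (26).

Third, put $d_+(w)=1-|w|$ and $d_-(w)=|w|^2$. Then
$$\mathbb E\int_{\{\tau-\xi<\zeta<\tau\}}d_\sigma(w)\le C\xi a^2\sum_{Q\in\partial_2P}\big(\delta+\min\{1,\langle m_Q^\sigma\rangle\}\big)+o(1)\mathcal X,\tag{27}$$
where the right side refers to the original states. Indeed, each block contributes at most $C\xi a^2$, so (20) takes care of the blocks outside $\partial_2P$. For the others we may also use
$$\mathbb E|z_Z|^2\le r^{-3}\langle N_b(Z)+1\rangle,$$
$$\mathbb E(1-|z_Z|)_+\le\Big\langle r^{-3}\int_Z(1-n_b)_++r^{-1}\mathcal T_b(Z)\Big\rangle+C\ell/r.$$
The differences between neighboring $z_Z$ give a negligible term, as in (25). Averaging over $\tau$ brings a factor $C\xi/a$, and (27) follows.

**Step 4.** *Extension of the condensate.* We extend $w$ from $\mathcal L$ to a function $u$ on $\Lambda\setminus G$. Let $\vartheta_1$ increase linearly from $0$ to $1$ as $\zeta$ goes from $\tau-\xi$ to $\tau$, and be constant otherwise. For $\sigma=-$ we take $u=\vartheta_1w$.

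For $\sigma=+$, letting $u$ fall to zero would cost as much as an interface. We must turn its phase instead. Let $\gamma=\delta^2/\log M$, so that $\gamma a\ge\xi$. Let $\vartheta_2$ increase linearly from $0$ to $1$ as $\zeta$ goes from $\tau-2\gamma a$ to $\tau-\gamma a$.

Choose a point $o$ uniformly in the disk $\{|o|\le1/2\}$. Let $\Pi_o$ be the projection of the unit disk onto the unit circle along the rays from $o$. On $\{|z-o|<1/M\}$ we interpolate it linearly along the rays, with $\Pi_o(o)=o$. Then
$$|\Pi_o(z)-z|\le C(1-|z|),\qquad\mathbb E_o|\nabla\Pi_o(z)|^2\le C\log M,\qquad\mathbb P_o\big(|\Pi_o(z)|<1\big)\le CM^{-2}.$$
We take
$$u=\vartheta_1w+(1-\vartheta_1)(1-\varepsilon)\,\Pi_o(\vartheta_2w+1-\vartheta_2).$$
This equals $1-\varepsilon$ outside $\mathcal L_{2\gamma a}$. Near $\partial\Lambda$ we multiply it by $\min(1,\operatorname{dist}(x,\partial\Lambda)/\xi)$.

For both signs, we have
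$$|\nabla u|\le CM/r,\qquad1-|u|\ge\varepsilon(1-\vartheta_1).\tag{28}$$
Denote the right side of (27) by $\mathcal Y$. By (23), (25) and (27),
$$\begin{aligned}\mathbb E\int_{\Lambda\setminus G}\Big(K|\nabla u|^2+|u|^2(1-|u|^2)\Big)\le{}&C\gamma\log M\,\mathcal X+C\Big(\frac{K\log M}{\gamma a}+\frac a{M^2}\Big)a^2\,\mathbb E\#\mathcal C\\&+C\mathcal Y+C\varepsilon\,\mathbb E|\Lambda\setminus G|+O(L^2).\end{aligned}\tag{29}$$
Here $\gamma\log M=\delta^2$, and the parenthesis on the right is at most $\delta\xi$.

We now apply to the kept bosons the Weyl operator which replaces $\psi_1$ by $\psi_1+\varphi$, where $\varphi=(1-\chi)u\in H_0^1(\Lambda)$. On $\mathcal L$,
$$\nabla(\psi_1+\varphi)\,\mathcal U\Psi=\chi\,\mathcal U\nabla\psi\,\Psi+(1-\chi)\nabla w\,\mathcal U\Psi+\Delta\,\nabla\chi.$$
By (23), (25) and (26), the mean kinetic energy of the two species is now at most
$$\mathbb E\Big[\langle\eta\mathcal T_h(G)+K\mathcal T_b(G)\rangle+K\int_{\Lambda\setminus G}|\nabla u|^2\Big]+C\delta^2\mathcal X.\tag{30}$$

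**Step 5.** *Screening.* After the displacement, the density is $\rho_1+j+|\varphi|^2$, where
$$j=1_{\mathcal L}\,(\bar\varphi\psi_1+\varphi\psi_1^*).$$
We may restrict $j$ to $\mathcal L$ because the energy is normal ordered and $\psi_1(x)\,\mathcal U\Psi=0$ outside $G$. The charges $j_Y=\int_Yj$ must also be screened. We estimate them from the discarded bosons, so as not to disturb the kept ones.

Let
$$\tilde j_Y=\int_{Y\cap\mathcal L}\frac\chi{\tilde\chi}\,(\bar\varphi\psi_2+\varphi\psi_2^*),\qquad\psi_\perp=\tilde\chi\psi_1-\chi\psi_2.$$
We have $|\varphi|\le\tilde\chi$ and
$$j_Y-\tilde j_Y=\int_{Y\cap\mathcal L}\tilde\chi^{-1}(\bar\varphi\psi_\perp+\varphi\psi_\perp^*).$$
On $\mathcal L$, the field $\psi_\perp$ annihilates the range of $\mathcal U$. Therefore the vectors $(j_Y-\tilde j_Y)\,\mathcal U\Psi$ are orthogonal to this range and to each other. Their squared norms are at most $|Y\cap\mathcal L|$.

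Let $J_Y$ be the compression of $\tilde j_Y$ to the states with at most $3\xi^{31/10}+1$ discarded bosons in $Y\cap\mathcal L$. By (19),
$$J_Y\,\mathcal U\Psi=\tilde j_Y\,\mathcal U\Psi,\qquad\|J_Y\|\le C_\delta\xi^{31/20}\lambda=o(\xi^{5/2}).$$
The $J_Y$ commute with each other and with all operators on the kept particles. We measure them, and we use the same letter for the outcome.

Let $\mathcal V$ be the union of the tiles contained in $\Lambda\setminus G$. The function
$$\rho_0=\theta+|\varphi|^2+(1-|u|^2)1_{\mathcal V}-1_\Lambda$$
is bounded and supported in $\mathcal L^+$. For each cell $Y$ meeting $\mathcal L^+$, choose a cube of side $\lambda$ in $\{\tau-4\lambda<\zeta<\tau-\lambda\}$, within $C\lambda$ of $Y$. Let $e_Y$ be its indicator function divided by $\lambda^3$. Define
$$p=(1-|u|^2)1_{\mathcal V}-\sum_Yq_Ye_Y,\qquad q_Y=y_Y+J_Y+\int_Y\rho_0.$$
By (19), $|q_Y|\le4\xi^{5/2}$, so $\sum_Y|q_Y|e_Y\le C\xi^{-1/5}$. By (28), $1-|u|^2\ge\varepsilon\xi^{-1/10}$ on the support of this sum. For large $K$, the function $p$ thus satisfies the assumptions of Lemma 4.

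We add the heavy particles given by that lemma. Their supports are disjoint from $G$, so symmetrizing or antisymmetrizing creates no exchange terms. The trial state $\Gamma'$ is the average of the resulting states over all choices and outcomes.

**Step 6.** *The Coulomb energy.* Let
$$\rho'=\rho_1+j+|\varphi|^2+p+\operatorname{div}E_1-1_\Lambda.$$
By Lemma 4, the Coulomb energy of $\Gamma'$ plus the kinetic energy of the new heavy particles is at most the expectation of
$$:\!D(\rho')\!:\ +\int_{\mathcal V}(C\varepsilon-c_*p^2),$$
where the colons denote normal ordering. We split $D=D_v+D(g*\cdot)$, where $D_v$ has kernel $v$.

*Short range.* Write $\rho'=(\rho_1-1_G)+j+\rho_2$, with
$$\rho_2=\rho_0+1_G-\theta-\sum_Yq_Ye_Y+\operatorname{div}E_1.$$
Since $v\ge0$, discarding particles lowers the pair energy. Hence
$$:\!D_v(\rho_1-1_G)\!:\ \le\frac12\sum_{x_i\in G}\sum_{i'\ne i}v(x_i-x_{i'})-\bar vN(G)+\frac{\bar v}2|G|+\bar vN(\mathcal L^+).$$
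The function $\rho_2$ is bounded by $C_\delta$, and $v*\rho_2$ vanishes on $G\setminus\mathcal L^+$. So its cross terms are negligible. Using $0\le\hat v\le\min(\bar v,4\pi/|k|^2)$, we see that $D_v(\rho_2)$ is at most $C\varepsilon^2|\Lambda\setminus G|$ plus a negligible term.

The term $:\!D_v(j)\!:$ is bounded by $C_\delta N(\mathcal L)$. The cross term of $\rho_1$ and $j$ equals
$$2\operatorname{Re}\int_{\mathcal L}\big\langle\varphi(x)\,(v*\rho_1)(x)\,\mathcal U\Psi,\ \psi_1(x)\,\mathcal U\Psi\big\rangle\,dx.$$
Since $v\in L^2$ has compact support, this is at most $C_\delta\mathbb E\langle\mathcal K(\mathcal L^+)\rangle$. The same bound holds for the cross term of $1_G$ and $j$. All these terms are negligible.

*Long range.* Removing the normal ordering produces $-v_0N(G)$, up to a negligible term. To bound $D(g*\rho')$, recall that a gradient has the least $L^2$ norm among all fields with a given divergence. This remains true for fields with values in a Hilbert space. By (16), the vector $(g*\rho')\,\mathcal U\Psi$ is the divergence of
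$$\theta E+g*E_1+E_2+E_3,$$
where $E_2$ is any field with
$$\operatorname{div}E_2=\sum_Y\Big(\sigma_Y-\Big(\int\sigma_Y\Big)\,g*e_Y\Big),\qquad\sigma_Y=1_Ys+g*\big(1_Y(j+\rho_0)\big),$$
and
$$E_3=\nabla\Delta^{-1}g*\Big[(\rho_1-\theta\rho)+\sum_Y(s_Y-y_Y)e_Y+\sum_Y(j_Y-J_Y)e_Y\Big].$$
In these formulas, a function $h$ of the original configuration stands for the vector $\mathcal Uh\Psi$. Every other operator is applied to $\mathcal U\Psi$.

For $E_2$, we solve one Neumann problem for each $Y$, in a cube of side $C\lambda$. Since $\sigma_Y$ is supported in boundedly many slabs of thickness $C_\delta$, duality and (18) give
$$\|E_2\|^2\le C_\delta\lambda\sum_Y\|\sigma_Y\|^2\le C_\delta\lambda\,\mathbb E\Big\langle\int_{\mathcal L^+}(1+|E|^2)+\sum_{q\subset\mathcal L^+}N(q)^2\Big\rangle.$$
The last expression involves only functions of $X$, which the measurements do not affect. Its average over $\tau$ is therefore at most $C_\delta(\lambda/a)\mathcal X$, which is negligible.

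The field $E_3$ is not local, but it is *exactly orthogonal* to $\theta E$. For its first two terms this is because they have mean zero given $X$. For the third it was shown in Step 5. The same facts show that each of the three terms is a sum of orthogonal contributions. Thus
$$\|E_3\|^2\le C_\delta\,\mathbb E\big[N(\mathcal L)+\lambda a^2\#\mathcal C\big],$$
which is negligible.

Finally, $g*E_1+E_2$ vanishes on $G\setminus\mathcal L_{C\lambda}$. Its cross term with $\theta E$ is controlled by Cauchy–Schwarz and (23). Altogether,
$$\mathbb E\langle D(g*\rho')\rangle\le2\pi\,\mathbb E\Big\langle\int_G|E|^2\Big\rangle+C\varepsilon^2\,\mathbb E|\Lambda\setminus G|+o(1)\mathcal X.$$

**Step 7.** *Conclusion.* The number of bosons in $\Gamma'$ is $N_b(G)+\int_{\Lambda\setminus G}|u|^2$, up to a negligible term. Also
$$c_*-\mu|u|^2-c_*(1-|u|^2)^2\le c_*|u|^2(1-|u|^2)+C\varepsilon.$$
Combining (29), (30) and Step 6, we obtain
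$$\begin{aligned}\operatorname{tr}(H-\mu N_b)\Gamma'+c_*|\Lambda|\le{}&\mathbb E\langle\mathcal E(G)\rangle+C\delta^2\mathcal X+C\delta\xi a^2\,\mathbb E\#\Xi\\&+C\mathcal Y+C\varepsilon\,\mathbb E|\Lambda\setminus G|+O(L^2).\end{aligned}$$

We turn to the entropy. By (S1), the splitting loses at most the entropy of the particles discarded in $P$. By (S3), measuring the $z_Z$ and the $J_Y$ loses at most the entropy of the bosons discarded in $P$. The displacement is unitary, and averaging raises the entropy. The discarded particles lie in $\Xi$ and $\tilde\chi$ is Lipschitz. So (S4) gives, for $T\le T_0(\delta,\eta)$,
$$TS(\Gamma')\ge T\,\mathbb E\,S(P)-\delta^2\mathcal X.$$

Last, $\mathcal E(G)=\mathcal E(P)-\mathcal E(P\setminus G)$, and $\mathcal R\subset P\setminus G\subset\Xi$. By Proposition 1 in each factor, together with (22),
$$\mathbb E\langle\mathcal E(P\setminus G)\rangle\ge(c\delta-o(1))\mathcal X-C\varepsilon a^3\,\mathbb E\#\Xi.$$
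For small $\delta$, the term $c\delta\mathcal X$ absorbs $C\delta^2\mathcal X$ and all negligible terms. These include the change of $\Phi(P)$ caused by the position measurements. We bound $\mathbb E\#\Xi$ by (20) and use (2). This proves the inequality of Proposition 3. Without pieces the boson density is $L^{-3}\int|u|^2$, which gives the last statement. ∎

*Proof of Lemma 4.* Take a random configuration within $\varepsilon$ of the infimum in (1). Rescale it so that its intensity $\rho$ lies in $[1+\varepsilon,1+2\varepsilon]$ and the side of its cube divides $L$. This is possible for large $L$, and it defines the tiles.

Divide the cube into small cubes of side $t$. If one of them contains $k$ points, replace them by $k$ smooth orbitals with disjoint supports in it. Since $k\le C_\delta$, these may be chosen with densities at most $C_\delta t^{-3}$ and with $\int|\nabla\cdot|^2\le C_\delta t^{-2}$.

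The interaction of two orbitals is at most $C_\delta/|x_i-x_j|$. By dominated convergence, the mean interaction converges to that of the points as $t\to0$. The mean density is bounded by $C_\delta$, and it has the same integral as $\rho$ on each small cube. It therefore differs from $\rho$ by the divergence of a field of size $C_\delta t$ supported in the tile. We fix $t$ small, and then $\eta_0$ so small that the kinetic energy per volume is at most $\varepsilon$.

Use independent copies in the tiles of $\mathcal V$. Keep each orbital independently with probability $\bar p/\rho$, where $\bar p$ is the mean of $p$ on the tile. In one tile, the mean interaction minus $D$ of the mean density is multiplied by $(\bar p/\rho)^2$. Different tiles interact through their mean densities. On each tile, $\bar p-p$ is the divergence of a field bounded by $C_\delta$ times the oscillation of $p$. This gives both statements. ∎

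### 2.3. Proof of Proposition 1: local lower bound

**Step 1.** *The classical correlation energy.* We first show that $m$ points in a cube of side $\ell$ satisfy, with $\ell'=\ell+R$,
$$\sum_{i<j}v(x_i-x_j)\ge\frac{\bar v\,m^2}{2\ell'^3}-c_*\frac{m^{4/3}}{\ell'}-C\varepsilon m.\tag{31}$$
The proof uses the computation of Graf and Schenker [GS]. The bound is closely related to the equality of the jellium and uniform electron gas energies [CoP, LLS2].

Let $\triangle=\{0<x^1<x^2<x^3<t\}$, and let $h(|x|)$ be the rotation average of $|\triangle\cap(\triangle+x)|/|\triangle|$. Before averaging, this ratio is $(1-|x|/t_e)_+^3$, where $t_e$ depends on the direction of $x$ and is comparable to $t$. The Fourier transform of $(1-h)/|x|$ is $4\pi|k|^{-2}\int_0^\infty(-h'(s))\cos(|k|s)\,ds$, and
$$\int_0^13(1-s)^2\cos(ys)\,ds=\frac{6(y-\sin y)}{y^3}\ge\frac1{1+Cy^2}.$$
On the other hand, $\hat g(k)^2\le(1+cR^2|k|^2)^{-1}$. Take $t$ equal to a small universal multiple of $R$. Then $v_1=v-h/|x|$ is continuous, positive definite and supported in $B(0,R)$, and $v_1(0)\le C\varepsilon$. Fourier series on the torus of side $\ell'$ give
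$$\sum_{i<j}v_1(x_i-x_j)\ge\frac{m^2}{2\ell'^3}\int v_1-C\varepsilon m.$$

Now repeat the points with period $\ell'$, translate and rotate them at random, and keep those in $\triangle$. This configuration has intensity $\rho=m/\ell'^3$. A cube is made of six congruent copies of $\triangle$, so we may apply (1) to six independent copies of the configuration. This yields
$$\frac1{\ell'^3}\sum_{i<j}\frac{h(|x_i-x_j|)}{|x_i-x_j|}-\frac{\rho^2}2\int\frac h{|x|}\ge-c_*\rho^{4/3}.$$
Adding the two bounds proves (31).

**Step 2.** *One cube.* Let $\mathcal E_0=\frac12(\eta\mathcal T_h+K\mathcal T_b)+2\pi\int|E|^2$. We claim that, for $\ell$ large and then $K$ large,
$$\mathcal E(C_x)\ge\mathcal E_0(C_x)+\ell^3\big(cW(n_b(x))-C\varepsilon\big).\tag{32}$$
Drop all pairs not contained in $C_x$. Fix which particles lie in $C_x$, and fix all positions except those of the bosons in $C_x$. Let $n_h$ and $n=n_h+n_b$ be the heavy and total densities in $C_x$.

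If $n\ge8$, then (32) follows from (31), because $\bar v$ is large. If $n\le8$, it is also clear unless the pair energy of the heavy particles is at most $C\bar v\ell^3$. In this remaining case we use that $v\ge c$ at distances up to $\sqrt3$. By Cauchy–Schwarz, at most $C_R\ell^{5/2}$ heavy particles then lie within $R$ of $\partial C_x$.

Average the pair energy over independent uniform positions of the bosons, and apply (31) to the heavy particles. For $\ell=\ell(\delta)$ large, the result is at least
$$\ell^3\big(\tfrac12\bar vn^2-c_*n_h^{4/3}-C\varepsilon\big).$$
The part of the pair energy which involves bosons is nonnegative, and its $L^2$ norm for the uniform measure is at most $C_\delta$. The form $\frac K2\mathcal T_b(C_x)$ has the gap $\pi^2K/2\ell^2$ above the constant function. Hence, for large $K$, the sum of this form and the pair energy is at least the above average minus $1$. Thus $\ell^{-3}(\mathcal E-\mathcal E_0)(C_x)$ is at least
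$$\tfrac12\bar v(n-1)^2+c_*\big(1-n_b-n_h^{4/3}\big)-C\varepsilon.$$
Since $y-y^{4/3}\ge c\min(y,1-y)$ on $[0,1]$, the middle term is at least $cW(n_b)-C|n-1|$. The first term absorbs $C|n-1|$, with an error $C/\bar v\le C\varepsilon$. This proves (32).

**Step 3.** *General sets.* Since $v\ge c$ at distances up to $\sqrt3$, we have $\mathcal E(A)\ge\mathcal E_0(A)-C_\delta$ for every $A\subset C_x$. Insert this and (32) into
$$\mathcal E(U)=\ell^{-3}\int\mathcal E(U\cap C_x)\,dx.$$
We obtain
$$\mathcal E(U)\ge\mathcal E_0(U)+c\int_{C_x\subset U}W(n_b)-C\varepsilon|U|-C_\delta|\partial U|.$$
The same lower bound on $v$ also gives $\mathcal E(U)\ge c\sum_{q\subset U}N(q)^2-C_\delta|U|$. Take the convex combination of the two inequalities, with weight $\kappa=\varepsilon/C_\delta$ on the second. This proves the bound for $\langle\mathcal E(U)\rangle$. By (S4), the term $TS(U)$ is absorbed by $\mathcal K(U)$ when $T\le T_0(\delta,\eta)$. ∎

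### 2.4. Proof of Proposition 2: cost of an interface

Let $A=\{x:n_b(x)>1/2\}$, and define its perimeter at scale $\xi$ by
$$\mathcal P=\xi^{-3}\int_{\xi/2\le|y|_\infty\le\xi}dy\int_{2Q}|1_A(x+y)-1_A(x)|\,dx.$$
Write $\mathcal W=\int_{C_x\subset3Q}W(n_b)$.

**Step 1.** *Geometry.* The assumption $m_Q^\pm\ge\delta$ implies that $2Q\cap A$ and $2Q\setminus A$ both have volume at least $\delta a^3-\mathcal W$. Let $h$ be the convolution of $1_A$ with a smooth probability density at scale $\xi$, supported in $\{\xi/2\le|y|_\infty\le\xi\}$. On $2Q$ we have
$$\|h-1_A\|_1\le C\mathcal P,\qquad\|\nabla h\|_1\le C\mathcal P/\xi.$$
Either $\mathcal P+\mathcal W\ge c\delta a^3$, or the sets $\{h\ge3/4\}$ and $\{h\le1/4\}$ both have volume at least $\delta a^3/4$ in $2Q$. In the second case, the Sobolev–Poincaré inequality $\|h-\bar h\|_{3/2}\le C\|\nabla h\|_1$ gives $\mathcal P\ge c\xi(\delta a^3)^{2/3}$. Since $\delta a\ge\xi$, in both cases
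$$\mathcal P+\mathcal W\ge c\delta^{2/3}\xi a^2.\tag{33}$$

**Step 2.** *Kinetic energy.* Let $N_1,N_2$ be the numbers of bosons in the disjoint cubes $C_x$ and $C_{x+y}$. Put $N=N_1+N_2$ and
$$N_\pm=\frac12\int_{C_x}\big(\psi(z+y)\pm\psi(z)\big)^*\big(\psi(z+y)\pm\psi(z)\big)\,dz.$$
The operators $(N_1-N_2)/2$ and $(N_+-N_-)/2$ are two components of a spin of size at most $N/2$. Hence $(N_1-N_2)^2\le2N+4N_+N_-$. All these operators commute with $N$, so
$$\big(\sqrt{N_1}-\sqrt{N_2}\big)^2\le2+4N_-.$$
Integrating over $x$, we get
$$\int_{2Q}\Big(\sqrt{n_b(x+y)}-\sqrt{n_b(x)}\Big)^2dx\le C\ell^{-3}a^3+C|y|^2\,\mathcal T_b(3Q).$$
Also $|1_A(x+y)-1_A(x)|$ is at most a constant times the sum of this integrand, $W(n_b(x))$ and $W(n_b(x+y))$. Therefore
$$\langle\mathcal P\rangle\le C\langle K\mathcal T_b(3Q)+\mathcal W\rangle+C\varepsilon a^3.$$
Together with (33) and (2), this proves Proposition 2. ∎
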